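\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newcommand{\OT}{\mathrm{OT}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\Beta}{\mathrm{Beta}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\konvD}{\xrightarrow{\;\mathcal{D}\;}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
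\numberwithin{equation}{section}

\title{Entropic Linearization and Exact Fluctuations of\\ Gaussian Optimal Matching in High and Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fluctuations of the quadratic optimal transport (OT) cost between two Gaussian samples of size $n$ when the observations are infinite-dimensional or their dimension grows with $n$. This includes the \emph{null hypothesis} of equal distributions, under which the available central limit theorem on Hilbert spaces degenerates. Up to a remainder of negligible variance, the unregularized cost is an average of independent terms. These are the potentials of \emph{entropic} OT, taken at the regularization for which the entropic plan has mutual information $\log n$. We deduce the exact asymptotic variance and a normal limit law. The error bounds have universal constants and hold for arbitrary pairs of Gaussian measures. For Brownian paths in $L^2[0,1]$ the variance is asymptotic to $c/(n\log^3 n)$, with an explicit constant $c\approx0.0229$.

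The proof rests on Kantorovich duality. An entropy inequality shows that the empirical potentials follow the entropic ones at short distances. In infinite dimension this is not enough, because the spectral gap of the entropic plan closes too quickly. We control long distances by \emph{thinning} the sample and by realizing the resulting change of measure as a small displacement of the observations.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} Central limit theorem, optimal matching, Wasserstein distance, entropic optimal transport, functional data, Kantorovich potential

\medskip
\noindent\textbf{\textit{MSC 2020 subject classification:}} Primary: 60F05, 60G15, 62E20; Secondary: 49Q22, 60D05, 62R10

\section{Introduction}

Optimal transport (OT) is often used to compare samples of curves, images or long feature vectors. Such samples are very sparse in their ground space, and the empirical OT cost stays far from its population value at any realistic sample size. To interpret an observed cost, one needs to know how much it varies from sample to sample and which features of the data cause the variation.

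Let $\HC$ be a separable Hilbert space. For probability measures $\mu,\nu$ on $\HC$, write $\OT(\mu,\nu)$ for the least value of $\E\norm{X-Y}^2$ over all couplings of $X\sim\mu$ and $Y\sim\nu$. Given independent samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$ with empirical measures $\hat\mu_n$ and $\hat\nu_n$, the empirical cost is the value of the \emph{matching problem}
\begin{equation}\label{eq:matching}
\OT(\hat\mu_n,\hat\nu_n)=\min_{\tau}\frac1n\sum_{i=1}^n\norm{X_i-Y_{\tau(i)}}^2,
\end{equation}
where $\tau$ ranges over the permutations of $\{1,\dots,n\}$.

For fixed $\mu\neq\nu$ the fluctuations of \eqref{eq:matching} are well understood. Under regularity conditions on $\R^d$, \citet{dBL19} prove that the cost, centered at its mean and multiplied by $\sqrt n$, is asymptotically normal, with the variance of the Kantorovich potentials. \citet{GHS23} obtain a central limit theorem (CLT) of this kind on Hilbert spaces. Under the null $\mu=\nu$ the potentials are constant and these limits vanish. Whether a non-degenerate limit exists at another rate was asked by \citet{dBL19}, and the question appears again in \citet[Section~7, Problem~3]{dBGLR25}. Answers have long been available on the real line \citep{dBGU05} and on finite spaces \citep{SM18}. Recently, \citet{FM26} and \citet{Feng26} settled the one-sample problem for the uniform measure on the flat torus in each fixed dimension $d\geq2$. For $d\geq5$ the limit is normal, and the variance is determined up to constants that depend on $d$. For the assignment problem with independent costs, a CLT is due to \citet{Mordant26}.

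For infinite-dimensional data the literature concerns the \emph{size} of the empirical cost. \citet{BLG14} find its order for Gaussian measures on Banach spaces, which is $1/\log n$ for Brownian motion; see also \citet{Lei20}, \citet{HY26} and \citet{Coste26}. Gaussian concentration, as used by \citet{BLG14}, then bounds the fluctuations of the Brownian cost by order $(n\log n)^{-1/2}$. We are not aware of a non-degenerate null limit, or of the order of the null variance, for any infinite-dimensional Gaussian measure. The results on the torus do not extend to this setting, since they rely on translation invariance and on geometric estimates in a fixed dimension.

We solve the problem for Gaussian measures whose effective dimension diverges. Consider first $\mu=\nu=\NC(0,\Sigma)$, where $\Sigma$ has positive eigenvalues $\lambda_1\geq\lambda_2\geq\dots$ with eigenvectors $e_k$. Define $\eps_n>0$ and correlations $\rho_k\in(0,1)$ by
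\begin{equation}\label{eq:rho}
\lambda_k(1-\rho_k^2)=\eps_n\rho_k,\qquad -\frac12\sum_k\log(1-\rho_k^2)=\log n.
\end{equation}
The Gaussian coupling with these correlations is an entropic OT plan \citep{JMPC20}, and the second equation fixes its mutual information. Such information constraints are familiar from random coding \citep{SLY15,BWO23}. Our main result (Theorem~\ref{thm:main}) shows that the potential $f_n(x)=\sum_k(1-\rho_k)\langle x,e_k\rangle^2$ of this plan \emph{linearizes} the matching cost. That is, $\OT(\hat\mu_n,\hat\nu_n)-\hat\mu_n(f_n)-\hat\nu_n(f_n)$ has negligible variance. Consequently,
\begin{equation}\label{eq:introCLT}
\sqrt n\;\frac{\OT(\hat\mu_n,\hat\nu_n)-\E[\OT(\hat\mu_n,\hat\nu_n)]}{2\big(\sum_k\lambda_k^2(1-\rho_k)^2\big)^{1/2}}\konvD\NC(0,1),
\end{equation}
with convergence of variances, in each of the following settings.
\begin{itemize}
\item[\textbf{(F)}] The covariance $\Sigma$ is fixed, has infinite rank, and $\log(1/\lambda_k)=o(k^{1/3})$.
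\item[\textbf{(H)}] The covariance is the identity on $\R^d$, and $n,d\to\infty$ with $\log n=o(d^{4/3})$.
\end{itemize}
Setting \textbf{(F)} contains every spectrum of polynomial decay. For Brownian motion the fluctuations have order $n^{-1/2}(\log n)^{-3/2}$, a factor $\log n$ below the concentration bound. Setting \textbf{(H)} places no upper bound on $d$. The theorem itself is non-asymptotic and allows $\mu\neq\nu$, so it also describes the transition between null and alternative.

As in \citet{dBL19}, we subtract a linear statistic and apply the Efron--Stein inequality to the remainder. Here the remainder is the value of a \emph{reduced} assignment problem (Section~\ref{sec:main}), and we have to show that its Kantorovich potentials are of polylogarithmic size. Section~\ref{sec:local} bounds their increments along a nearly optimal coupling. Section~\ref{sec:global} shows that their local averages cannot fall far below a deterministic function. Section~\ref{sec:variance} combines these facts with the symmetry between the two samples. Settings \textbf{(F)} and \textbf{(H)} are worked out in Section~\ref{sec:examples}, and the coupling is constructed in Appendix~\ref{app}.

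\paragraph*{Notation}
We write $\mu(f)=\int f\dif\mu$ and $a_\pm=\max(\pm a,0)$. The $L^p$ norm of a random variable is $\norm{\cdot}_p$. For a function on $\R^d$ this norm refers to the standard Gaussian measure $\gamma$. The letters $c,C$ denote positive universal constants that may change between occurrences, and $\Phi$ is the standard normal distribution function.

\section{Central Limit Theorems for Gaussian Matching}\label{sec:main}

Let $\mu=\NC(x_0,\Sigma_\mu)$ and $\nu=\NC(y_0,\Sigma_\nu)$ be Gaussian measures on $\HC$ with $\Sigma_\mu^{1/2}\Sigma_\nu^{1/2}\neq0$. This operator is of trace class. Denote its positive singular values by $\lambda_k$, and choose orthonormal systems $(e_k)$ and $(e_k')$ with
\[
\Sigma_\mu^{1/2}\Sigma_\nu^{1/2}e_k'=\lambda_ke_k,\qquad\Sigma_\nu^{1/2}\Sigma_\mu^{1/2}e_k=\lambda_ke_k'.
\]
The first equation in \eqref{eq:rho} defines $\rho_k\leq\lambda_k/\eps_n$ as a continuous decreasing function of $\eps_n$. The sum in the second equation then decreases continuously from $\infty$ to $0$. Thus \eqref{eq:rho} has a unique solution for every $n\geq2$. We put
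\begin{equation}\label{eq:params}
\kappa=\sum_k\rho_k^2,\qquad B=3+\sum_k\frac{\rho_k^2}{1-\rho_k^2},\qquad L=\log B,
\end{equation}
and note that
\begin{equation}\label{eq:logn}
\kappa\leq2\log n\leq B.
\end{equation}
The number $\kappa$ is the \emph{effective dimension} at sample size $n$. Define coordinates
\[
\xi_k(x)=\lambda_k^{-1}\langle x-x_0,\Sigma_\nu^{1/2}e_k'\rangle,\qquad\xi'_k(y)=\lambda_k^{-1}\langle y-y_0,\Sigma_\mu^{1/2}e_k\rangle
\]
and the \emph{entropic potentials}
\begin{align*}
f_n(x)&=\norm{x-y_0}^2-\sum_k\lambda_k\rho_k\,\xi_k(x)^2,\\
g_n(y)&=\norm{y-x_0}^2-\norm{x_0-y_0}^2-\sum_k\lambda_k\rho_k\,\xi_k'(y)^2.
\end{align*}
Finally, let $\sigma_n^2=\Var_{X\sim\mu}[f_n(X)]+\Var_{Y\sim\nu}[g_n(Y)]$.

\subsection{Main Result}

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following statements hold for all $\mu,\nu$ as above and all $n\geq2$.
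\begin{enumerate}
\item[$(i)$] (Non-degeneracy) We have $\sigma_n^2\geq4\sum_k\lambda_k^2(1-\rho_k)^2\geq\eps_n^2\kappa$. The first inequality is an equality if $\mu=\nu$.
\item[$(ii)$] (Linearization and variance) If $\kappa\geq CL$, then
\begin{equation}\label{eq:linear}
\Var\big[\OT(\hat\mu_n,\hat\nu_n)-\hat\mu_n(f_n)-\hat\nu_n(g_n)\big]\leq C\,\frac{\eps_n^2L^3}{n},
\end{equation}
and hence
\[
\bigg|\frac{\sqrt{n\Var[\OT(\hat\mu_n,\hat\nu_n)]}}{\sigma_n}-1\bigg|\leq C\sqrt{\frac{L^3}{\kappa}}.
\]
\item[$(iii)$] (Normal approximation)
\[
\sup_{t\in\R}\Big|\PP\Big(\sqrt n\,\big(\OT(\hat\mu_n,\hat\nu_n)-\E[\OT(\hat\mu_n,\hat\nu_n)]\big)\leq t\sigma_n\Big)-\Phi(t)\Big|\leq\frac{CL}{\kappa^{1/3}}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We reduce the assertions to Theorem~\ref{thm:reduced} below. Let $X\sim\mu$ and $Y\sim\nu$ be independent. The variables $\xi_k(X),\xi_k'(Y)$ are independent and standard normal, and
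\[
\E[\xi_k(X)(X-x_0)]=\Sigma_\mu^{1/2}e_k,\qquad\E[\xi'_k(Y)(Y-y_0)]=\Sigma_\nu^{1/2}e'_k.
\]
These two vectors have inner product $\lambda_k$.

For $(i)$, Bessel's inequality for the orthonormal systems $(\xi_k^2-1)/\sqrt2$ and $(\xi_k'^2-1)/\sqrt2$ gives
\[
\sigma_n^2\geq2\sum_k\Big[\big(\norm{\Sigma_\mu^{1/2}e_k}^2-\lambda_k\rho_k\big)^2+\big(\norm{\Sigma_\nu^{1/2}e'_k}^2-\lambda_k\rho_k\big)^2\Big]\geq4\sum_k\lambda_k^2(1-\rho_k)^2,
\]
because the two squared norms add up to at least $2\lambda_k$. Moreover, $\lambda_k(1-\rho_k)=\eps_n\rho_k/(1+\rho_k)\geq\eps_n\rho_k/2$. If $\mu=\nu$, then $f_n=g_n=\sum_k\lambda_k(1-\rho_k)\xi_k^2$ almost surely, which gives equality.

For $(ii)$, the variable $\langle X-x_0,Y-y_0\rangle$ has second moment $\mathrm{tr}(\Sigma_\mu\Sigma_\nu)=\sum_k\lambda_k^2$, and its coefficient on $\xi_k(X)\xi_k'(Y)$ is $\lambda_k$. It therefore equals $\sum_k\lambda_k\xi_k(X)\xi'_k(Y)$. By \eqref{eq:rho}, almost surely,
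\[
\norm{X-Y}^2=f_n(X)+g_n(Y)+2\eps_n\,\ell\big(\xi(X),\xi'(Y)\big),
\]
with the \emph{reduced cost}
\begin{equation}\label{eq:ell}
\ell(x,y)=\sum_k\frac{\rho_k^2(x_k^2+y_k^2)-2\rho_kx_ky_k}{2(1-\rho_k^2)}.
\end{equation}
Writing $F_n=\min_\tau\sum_i\ell(\xi(X_i),\xi'(Y_{\tau(i)}))$, we obtain
\begin{equation}\label{eq:decomp}
\OT(\hat\mu_n,\hat\nu_n)=\hat\mu_n(f_n)+\hat\nu_n(g_n)+2\eps_nF_n/n.
\end{equation}
If there are finitely many $\lambda_k$, Theorem~\ref{thm:reduced} yields \eqref{eq:linear}. Otherwise, keep $n$ fixed and solve \eqref{eq:rho} for $\lambda_1,\dots,\lambda_d$ only. As $d\to\infty$, the solution converges to that of the full system. Since $\sum_k\lambda_k<\infty$, so do $\kappa$ and $B$, and the coefficients in \eqref{eq:ell} converge as summable sequences. The corresponding matching costs thus converge to $F_n$ in $L^2$, and the bounds of Theorem~\ref{thm:reduced} pass to the limit. The second claim in $(ii)$ follows from $(i)$ and the triangle inequality.

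For $(iii)$ we may assume that $(ii)$ applies, as the bound is otherwise trivial. The centered version of $f_n(X)+g_n(Y)$ lies in the first two Wiener chaoses, so its $L^3$ norm is at most $2\sigma_n$ \citep[Chapter~5]{Janson97}. By the Berry--Esseen theorem, the standardized linear term in \eqref{eq:decomp} is within $Cn^{-1/2}$ of $\NC(0,1)$ in Kolmogorov distance. By \eqref{eq:logn} this is at most $C\kappa^{-1/3}$. The centered and standardized remainder has second moment at most $CL^3/\kappa$. By Chebyshev's inequality it contributes at most $t+CL^3/(\kappa t^2)$ for any $t>0$. Take $t=L\kappa^{-1/3}$.
\end{proof}

\begin{remark}[Centering]
Under the null, and when $(ii)$ applies, \eqref{eq:decomp} and $\E F_n\geq0$ give $\E[\OT(\hat\mu_n,\hat\nu_n)]\geq2\sum_k\lambda_k(1-\rho_k)\geq\sigma_n$. The bias thus exceeds the fluctuations by a factor of at least $\sqrt n$, and the mean cannot be replaced by the population cost.
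\end{remark}

\begin{remark}[Permutation distribution]
If $\mu=\nu$, the linear term $\hat\mu_n(f_n)+\hat\nu_n(f_n)$ depends only on the unordered pooled sample. By \eqref{eq:linear}, the expected conditional variance of the cost given the pooled sample is at most $C(L^3/\kappa)\,\sigma_n^2/n$. When $L^3/\kappa\to0$, the permutation distribution is therefore degenerate on the scale of \eqref{eq:introCLT}. Permutation tests remain exact, but permutations do not estimate the sampling variance.
\end{remark}

\subsection{The Reduced Assignment Problem}

From here through Section~\ref{sec:variance}, fix $d<\infty$ and $\rho_1,\dots,\rho_d\in(0,1)$. Put $\theta_k=1-\rho_k^2$ and assume that $\prod_k\theta_k^{-1/2}=n$ is an integer. Let $\kappa,B,L$ and $\ell$ be given by \eqref{eq:params} and \eqref{eq:ell}. The points $X_i,Y_j$ are now independent with law $\gamma$ on $\R^d$. For $k\leq n$ set
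\[
F_k=\min_\tau\sum_{i=1}^k\ell(X_i,Y_{\tau(i)}),\qquad U_k=\E F_k,\qquad\bar u_k(x)=\E[F_k\mid X_1=x]-U_k.
\]
The optimal permutation is almost surely unique. Since $\ell$ is symmetric, conditioning on $Y_1$ gives the same function $\bar u_k$.

\begin{theorem}[Variance of the reduced cost]\label{thm:reduced}
There are universal constants $C_0,C$ such that $\kappa\geq C_0L$ implies $0\leq\E F_n\leq CLn$ and $\Var[F_n]\leq CL^3n$.
\end{theorem}

We assume $\kappa\geq C_0L$ throughout the proof, and use the abbreviations
\[
m=n-1,\qquad\delta=B^{-15},\qquad\eta=\delta^8.
\]
By \eqref{eq:logn}, a large $C_0$ ensures $n\geq1/\eta$.

Three properties of $\ell$ will be used. First, $ne^{-\ell}$ is the density with respect to $\gamma\otimes\gamma$ of the Gaussian coupling with correlations $\rho_k$. Hence
\begin{equation}\label{eq:mass}
\int e^{-\ell(x,y)}\dif\gamma(x)=1/n\qquad\text{for all }y.
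\end{equation}

Second, consider the dual norms $|z|_\theta^2=\sum_kz_k^2/\theta_k$ and $|p|_*^2=\sum_k\theta_kp_k^2$. Call $\varphi$ \emph{semi-concave} if $\varphi-\frac12|\cdot|_\theta^2$ is concave. Then $\ell(\cdot,y)$ is semi-concave for each $y$.

Third, since $1/\theta_k\leq B$, we have
\[
\E[\ell(X_1,Y_1)^2]=(B-3)^2+\sum_k(\rho_k^4+\rho_k^2)/\theta_k^2\leq3B^2.
\]
A polynomial $Q$ of degree at most two in Gaussian variables satisfies $\PP(|Q|>t)\leq Ce^{-ct/\norm Q_2}$ \citep[Chapter~6]{Janson97}. Let $M$ be the largest absolute value of at most $Cn^2$ such polynomials, each with $\norm Q_2\leq CB$. A union bound and \eqref{eq:logn} give $\PP(M>t)\leq Ce^{B-ct/B}$, and so
\begin{equation}\label{eq:max}
\norm M_8\leq CB^2,\qquad\E\big[nM^2\one\{M>B^3\}\big]\leq C.
\end{equation}
Unless stated otherwise, $M$ is the maximum of $|\ell(X_i,Y_j)|$ over the points under consideration. The bounds \eqref{eq:max} persist if the $X_i$ have density at most $2$ with respect to $\gamma$. Replacing one point changes an optimal cost by at most $2M$, and adding one point to each sample changes it by at most $3M$. In particular,
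\begin{equation}\label{eq:crude}
\norm{\bar u_k}_8\leq CB^2,\qquad\Var[F_k]\leq CkB^4.
\end{equation}
The second bound uses the Efron--Stein inequality. It states that a function $F$ of independent variables satisfies $\Var[F]\leq\sum_i\E[(F-G_i)^2]$ whenever $G_i$ does not depend on the $i$-th variable \citep[Chapter~3]{BLM13}.

\section{Local Regularity along a Cheap Coupling}\label{sec:local}

Under the Gaussian coupling with density $ne^{-\ell}$, the cost $\ell$ has mean zero and variance $\kappa$. Its fluctuations are thus as large as those of the entropic potentials in the same units, and the coupling is too coarse for our purpose. The following lemma, proved in Appendix~\ref{app}, provides a modification whose cost is at most of order $L$. For a kernel $w$ we write $W\varphi(x)=\int w(x,y)\varphi(y)\dif\gamma(y)$.

\begin{lemma}[Cheap coupling]\label{lem:kernel}
There is a symmetric measurable $w\colon\R^d\times\R^d\to[0,\eta n]$ with the following properties.
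\begin{enumerate}
\item[$(i)$] $W1\leq1$ everywhere and $\gamma(W1)\geq1-\eta$.
\item[$(ii)$] $\ell(x,y)\leq CL$ whenever $w(x,y)>0$.
\item[$(iii)$] Every smooth semi-concave $\varphi\in L^2(\gamma)$ satisfies
\[
\iint(\varphi(x)-\varphi(y))^2w(x,y)\dif\gamma(x)\dif\gamma(y)\leq CL\big(\gamma(|\nabla\varphi|_*^2)+L\big).
\]
\end{enumerate}
\end{lemma}

By $(i)$ and symmetry, $W$ is a contraction on every $L^p(\gamma)$. Its empirical row sums are close to one. Indeed, let $k\geq\sqrt\eta\,n$, let $V_1,\dots,V_k$ be independent with law $\gamma$, and let $Z$ be either one of the $V_i$ or an independent copy. Then $\omega=k^{-1}\sum_iw(Z,V_i)$ satisfies
\begin{equation}\label{eq:rows}
\norm{\omega-1}_2\leq C\delta^2,\qquad\norm\omega_8\leq C,\qquad\norm{\omega-1}_4\leq CB^{-10}.
\end{equation}
To see this, note that each summand $w(Z,V_i)/k$ is at most $\sqrt\eta=\delta^4$, so a term with $V_i=Z$ can be discarded. Given $Z$, the other terms are independent. Their sum has mean at most $1$ and within $1/k$ of $W1(Z)$, variance at most $\delta^4$, and exponential moment at most $e^{e-1}$. Together with $\norm{1-W1}_2^2\leq\eta$, this gives the first two bounds. The third follows by H\"older's inequality.

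\begin{lemma}[Expected cost]\label{lem:energy}
If $\sqrt\eta\,n\leq k\leq n$, then $0\leq U_k\leq CLk$.
\end{lemma}

\begin{proof}
We have $F_k\geq-\sum_i\log\sum_je^{-\ell(X_i,Y_j)}$. Jensen's inequality and \eqref{eq:mass} give $U_k\geq k\log(n/k)\geq0$.

For the upper bound, let $\omega_i$ and $\omega_j'$ be the row and column sums of the matrix $(w(X_i,Y_j)/k)_{i,j\leq k}$. Scale down the rows whose sum exceeds one, and then the columns. The result is substochastic, and its mass falls short of $k$ by at most $D=\sum_i|\omega_i-1|+\sum_j|\omega'_j-1|$. Complete it to a doubly stochastic matrix. Birkhoff's theorem and Lemma~\ref{lem:kernel}$(ii)$ yield $F_k\leq CLk+MD$. By \eqref{eq:max} and \eqref{eq:rows}, $\E[MD]\leq CB^2\delta^2k$.
\end{proof}

Next we show that the cost changes little when a point is moved to one of its neighbors under $w$. We follow the semigroup approach to superconcentration \citep{Chatterjee14}. The required decay of the smoothed gradient comes from Lemma~\ref{lem:energy}. If this gradient were large, a shift of small entropy would lower the cost by more than \eqref{eq:mass} permits.

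\begin{lemma}[Local regularity]\label{lem:local}
Let $F_m'$ be obtained from $F_m$ by replacing $X_1$ with an independent copy $X_1'$. Then
\[
\E\big[w(X_1,X_1')(F_m-F_m')^2\big]\leq CL^2\qquad\text{and}\qquad\norm{\bar u_m-W\bar u_m}_2\leq CL.
\]
\end{lemma}

\begin{proof}
Write $F_m=\varphi(X_1)$, where the random function $\varphi$ depends on the other points. It has the form $\min_j\{\ell(\cdot,Y_j)+c_j\}$ and is therefore semi-concave. If $Y_J$ is the partner of $X_1$ in the optimal matching, then $\nabla\varphi(X_1)=\nabla_x\ell(X_1,Y_J)$ almost surely. Also $\E[\ell(X_1,Y_J)]=U_m/m\leq CL$ by exchangeability.

Let $(P_t)$ be the Ornstein--Uhlenbeck semigroup with generator $\sum_k\theta_k(\partial_k^2-x_k\partial_k)$. Its Dirichlet form is $\gamma(|\nabla\cdot|_*^2)$, and $\partial_kP_t=e^{-\theta_kt}P_t\partial_k$. Fix $t\in(0,1]$ and represent the coordinates of $X_1$ as
\[
e^{-\theta_kt}Z_k+(1-e^{-2\theta_kt})^{1/2}Z_k',
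\]
with independent $Z,Z'\sim\gamma$. Put $p=P_t\nabla\varphi(Z)$ and $z_k=-t\theta_kp_k/3$.

Condition on the other points. Given $Z$, the law of $X_1+z$ is a translate of the Gaussian law of $X_1$, whose variances are at least $\theta_kt/2$. By convexity of relative entropy, the law of $X_1+z$ has entropy relative to $\gamma$ at most the conditional mean of $|z|_\theta^2/t=t|p|_*^2/9$. The function $\Gamma=\sum_{j\leq m}e^{-\ell(\cdot,Y_j)}$ has $\gamma(\Gamma)\leq1$ by \eqref{eq:mass}. The variational formula for relative entropy therefore gives
\[
\E[\ell(X_1+z,Y_J)]\geq-\E[\log\Gamma(X_1+z)]\geq-\tfrac t9\,\E|p|_*^2.
\]
On the other hand, $p$ is the conditional mean of $\nabla\varphi(X_1)$ given $Z$ and the other points. Semi-concavity of $\ell$ thus yields
\[
\E[\ell(X_1+z,Y_J)]\leq CL-\tfrac t3\,\E|p|_*^2+\tfrac{t^2}{18}\,\E|p|_*^2.
\]
Applying \eqref{eq:max} to the polynomials $|\nabla_x\ell(X_1,Y_j)|_*^2$ shows that $\E|p|_*^2\leq CB^2$. Combining these bounds,
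\[
\E\,\gamma(|\nabla P_t\varphi|_*^2)\leq\E|p|_*^2\leq C\min(B^2,L/t).
\]
As the spectrum of $P_1$ lies in $[0,1]$, it follows that
\[
\E\,\gamma\big((\varphi-P_1\varphi)^2\big)\leq\E\,\gamma\big(\varphi^2-(P_1\varphi)^2\big)=2\int_0^1\E\,\gamma(|\nabla P_t\varphi|_*^2)\dif t\leq CL^2.
\]
The function $P_1\varphi$ is smooth and semi-concave. The first claim now follows from Lemma~\ref{lem:kernel}$(iii)$ for $P_1\varphi$ and from Lemma~\ref{lem:kernel}$(i)$ for $\varphi-P_1\varphi$.

By Jensen's inequality, the first claim implies $\norm{\bar u_mW1-W\bar u_m}_2\leq CL$. Since $\norm{\bar u_m(1-W1)}_2\leq CB^2\eta^{1/4}$ by \eqref{eq:crude}, the second claim follows.
\end{proof}

\section{Global Control of Potentials by Thinning}\label{sec:global}

The Poincar\'e constant of $(P_t)$ is $\max_k1/\theta_k$, which is of order $\kappa^2$ for Brownian motion. Lemma~\ref{lem:local} therefore leaves room for potentials that vary slowly but have variance far above $\kappa$. To exclude them, we study how the cost responds to a change in the sampling law. Let $U_k(\alpha)$ be the expectation of $F_k$ when the $X_i$ have law $\alpha$ and the $Y_j$ have law $\gamma$.

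The first lemma realizes an arbitrary bounded change of density by a small random displacement. It uses the Gaussian rotation of Maurey and Pisier \citep{Pisier86} and requires no regularity of the density.

\begin{lemma}[Change of measure]\label{lem:change}
Let $\psi\colon\R^d\to[0,1]$ be measurable, let $s\in[0,1/2]$, and put $\alpha=(1-s(\psi-\gamma(\psi)))\gamma$. Then, for $1\leq k\leq n$,
\[
U_k(\alpha)\leq U_k-ks\,\gamma(\psi\bar u_k)+CB^2ks^2.
\]
\end{lemma}

\begin{proof}
Fix a smooth function $a\colon\R\to[0,\pi/2]$ that equals $0$ on $(-\infty,1/2]$ and $\pi/2$ on $[1,\infty)$. Take independent $Z_i,Z_i'\sim\gamma$ and $T_i$ uniform on $[0,1]$, and put
\[
X_i(t)=Z_i\cos a(t)+Z_i'\sin a(t).
\]
Then $X_i(T_i)\sim\gamma$. For bounded measurable $\varphi$, integration over $T_i$ gives
\[
\E\big[\varphi(X_i(T_i+s\psi(Z_i)))-\varphi(X_i(T_i))\big]=s\,\E\big[\psi(Z_i)(\varphi(Z_i')-\varphi(Z_i))\big].
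\]
Hence $X_i(T_i+s\psi(Z_i))$ has law $\alpha$.

The function $\ell(X_i(t),Y_j)$ is a trigonometric polynomial of degree two in $a(t)$. Its $L^2$ norm is at most $2B$ at every angle, so its Fourier coefficients are quadratic Gaussian polynomials of norm at most $CB$. By \eqref{eq:max}, the variable $M'=\max_{i,j}\sup_t|\partial_t^2\ell(X_i(t),Y_j)|$ has mean at most $CB^2$.

Let $F(t_1,\dots,t_k)$ be the optimal cost for the points $X_i(t_i)$. It is a minimum of finitely many smooth functions. Wherever it is differentiable, its gradient is that of the optimal permutation. Using the permutation that is optimal at $T=(T_i)$ as a competitor, we get almost surely
\[
F\big((T_i+s\psi(Z_i))_i\big)\leq F(T)+s\sum_i\psi(Z_i)\,\partial_iF(T)+ks^2M'.
\]
Integrate the $i$-th summand first over $T_i$, and then over all other points. As $X_i(0)=Z_i$ and $X_i(1)=Z_i'$, this yields
\[
\E[\psi(Z_i)\,\partial_iF(T)]=\E\big[\psi(Z_i)(\bar u_k(Z_i')-\bar u_k(Z_i))\big]=-\gamma(\psi\bar u_k).\qedhere
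\]
\end{proof}

\begin{lemma}[Change of sample size]\label{lem:delete}
Let $\alpha$ be a probability measure with $|\mathrm d\alpha/\mathrm d\gamma-1|\leq2\delta$. Then, for $0\leq K\leq m$,
\[
U_{m-K}(\alpha)\leq U_m(\alpha)+CLK+CB^2\big(K^2/m+\delta^2n\big).
\]
\end{lemma}

\begin{proof}
Let $\tau$ be optimal for samples of size $m$ from $\alpha$ and $\gamma$. Delete $(X_i)_{i\in I}$ and $(Y_j)_{j\in J}$, where $I,J$ are independent uniform $K$-subsets, independent of the data. The sets $\tau^{-1}(J)$ and $\tau(I)$ are again independent, uniform and independent of the data. An optimal matching $\tau'$ between the points that they index thus has expected cost $U_K(\alpha)$.

Keep the edges of $\tau$ and $\tau'$ whose endpoints both survive. With $K'=|I\cap\tau^{-1}(J)|$, at most $2K'$ edges of $\tau'$ are lost, and at most $K'$ surviving points on each side are unmatched. Match these arbitrarily. The total cost is at most
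\[
F_m-\sum_{i\in I}\ell(X_i,Y_{\tau(i)})-\sum_{i\in\tau^{-1}(J)}\ell(X_i,Y_{\tau(i)})+\mathrm{cost}(\tau')+4K'M.
\]
The number $K'$ is independent of the data and has mean $K^2/m$. Therefore,
\[
U_{m-K}(\alpha)\leq(1-2K/m)\,U_m(\alpha)+U_K(\alpha)+CB^2K^2/m.
\]
Write $\alpha=(1-2\delta)\gamma+2\delta\alpha'$ with a probability measure $\alpha'\leq2\gamma$. A sample from $\alpha$ then arises from a sample from $\gamma$ by replacing each point with probability $2\delta$, so $|U_k(\alpha)-U_k|\leq CB^2\delta k$ for $k\leq n$. Lemma~\ref{lem:energy} gives $U_m\geq0$. Together with the bound $U_K\leq CB^2K$ for $K<\sqrt\eta\,n$, it also gives $U_K\leq CLK+CB^2\sqrt\eta\,n$. The claim follows because $\delta K\leq K^2/m+\delta^2n$.
\end{proof}

An \emph{optimal dual pair} for $F_m$ consists of numbers $(u_i)_{i\leq m}$ and $(v_j)_{j\leq m}$ with $u_i+v_j\leq\ell(X_i,Y_j)$ for all $i,j$ and $\sum_iu_i+\sum_jv_j=F_m$. The constraints are tight on the optimal matching, which implies $|u_i+v_j|\leq3M$ for all $i,j$. The response of the cost to a change of mass is bounded from below by its pairing with \emph{every} optimal dual pair. This is one half of the formula for the directional derivative of the OT cost \citep{SM18,HKSM22}. We compare it with the upper bounds of the last two lemmas.

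\begin{proposition}[Deterministic lower envelope]\label{prop:envelope}
There is a universal constant $C_*$ with the following property. Let $(u_i),(v_j)$ be any random optimal dual pair for $F_m$, and put $\bar v=m^{-1}\sum_{j\leq m}v_j$. For $k\in\{m,n\}$ define
\[
\Delta(z)=\Big(W\bar u_k(z)-C_*L-\frac1m\sum_{i\leq m}w(z,X_i)(u_i+\bar v)\Big)_+.
\]
Let $N=\lceil\sqrt\eta\,n\rceil$, and let $(Z_l)_{l\leq N}$ be $(X_l)_{l\leq N}$, or $(Y_l)_{l\leq N}$, or an independent sample from $\gamma$. Then
\[
\frac1N\sum_{l\leq N}\E[\Delta(Z_l)^2]\leq CB^{-4}.
\]
The same holds with the roles of the two samples exchanged.
\end{proposition}

\begin{proof}
\textit{Step 1. One test function.} Fix a measurable $\psi\colon\R^d\to[0,1]$. Delete each $X_i$ independently with probability $\delta\psi(X_i)$. If $K$ points are deleted, also delete $K$ uniformly chosen points $Y_j$. Let $H_\psi$ be the conditional expectation, given the data, of the optimal cost of the remaining points. The dual pair stays feasible after the deletion, so
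\begin{equation}\label{eq:weakdual}
H_\psi-F_m\geq-\delta\sum_i\psi(X_i)(u_i+\bar v).
\end{equation}
The number $K$ is binomial with parameters $m$ and $\delta\gamma(\psi)$. Given the deleted indices, the remaining $X_i$ are independent with the law $\alpha$ of Lemma~\ref{lem:change}, where $s=\delta/(1-\delta\gamma(\psi))\in[\delta,\delta+2\delta^2]$. Thus $\E H_\psi=\E[U_{m-K}(\alpha)]$.

We apply Lemma~\ref{lem:delete}, noting that $\E K^2/m\leq2\delta^2n$, and then Lemma~\ref{lem:change}. If $k=n$, we also use $|U_n(\alpha)-U_m(\alpha)|+|U_n-U_m|\leq CB^2$. With \eqref{eq:crude} this gives
\[
\E[H_\psi-F_m]\leq-\delta m\,\gamma\big(\psi(\bar u_k-C_*L)\big)+CB^2\delta^2n
\]
for a universal $C_*$. Put $\Xi(\psi)=H_\psi-F_m-\E[H_\psi-F_m]$. In view of \eqref{eq:weakdual},
\begin{equation}\label{eq:Lambda}
\Lambda(\psi):=\gamma\big(\psi(\bar u_k-C_*L)\big)-\frac1m\sum_i\psi(X_i)(u_i+\bar v)\leq CB^2\delta+\frac{\Xi(\psi)}{\delta m}.
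\end{equation}
This holds for all $\psi$ simultaneously.

\medskip
\textit{Step 2. Many test functions.} For $I\subseteq\{1,\dots,N\}$ let $\psi_I=N^{-1}\sum_{l\in I}w(Z_l,\cdot)$ and $\tilde\psi_I=\min(\psi_I,1)$. We claim that
\begin{equation}\label{eq:uniform}
\E\max_I\Xi(\tilde\psi_I)\leq CB^3\big(\sqrt{nN}+N\big)\leq CB^3\delta^2n.
\end{equation}
Truncate $\ell$ to $[-B^3,B^3]$. This changes $F_m$ and each $H_\psi$ by at most $nM\one\{M>B^3\}$, whose mean is bounded by \eqref{eq:max}. For the truncated cost, replacing one point changes $H_\psi-F_m$ by at most $CB^3$. Indeed, if the deletions use the same uniform variables and the same random ordering of the $Y_j$, the remaining samples differ by at most one replacement or by one added pair.

Suppose that the $Z_l$ are independent of the data, and condition on them. By the bounded differences inequality \citep[Chapter~6]{BLM13}, each of the $2^N$ truncated variables $\Xi(\tilde\psi_I)$ is centered and sub-Gaussian with variance factor $CnB^6$. Their maximum has mean at most $CB^3\sqrt{nN}$. If the $Z_l$ are sample points, we first replace them in the data by independent copies, keeping the test functions fixed. This changes each $\Xi(\tilde\psi_I)$ by at most $CB^3N$, and \eqref{eq:uniform} follows.

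\medskip
\textit{Step 3. Conclusion.} The functional $\Lambda$ is linear and $W1\leq1$. Choosing $I=\{l:\Delta(Z_l)>0\}$ therefore shows that $N^{-1}\sum_l\Delta(Z_l)\leq\max_I\Lambda(\psi_I)$. Moreover, $0\leq\psi_I-\tilde\psi_I\leq(\psi_{\{1,\dots,N\}}-1)_+$. Thus \eqref{eq:max}, \eqref{eq:crude} and \eqref{eq:rows} give
\[
\E\max_I|\Lambda(\psi_I)-\Lambda(\tilde\psi_I)|\leq CB^2\delta^2.
\]
Let $\Delta_0=\Delta(Z_l)$ for a uniformly random index $l$. By \eqref{eq:Lambda} and \eqref{eq:uniform}, $\norm{\Delta_0}_1\leq CB^3\delta=CB^{-12}$. By \eqref{eq:max}, \eqref{eq:crude} and \eqref{eq:rows}, $\norm{\Delta_0}_4\leq CB^2$. Hence $\norm{\Delta_0}_2^2\leq\norm{\Delta_0}_1^{2/3}\norm{\Delta_0}_4^{4/3}\leq CB^{-4}$.
\end{proof}

\section{Variance of the Reduced Cost}\label{sec:variance}

We now select potentials that describe the effect of one observation exactly. For $j\leq n$, let $F^{(j)}$ be the optimal cost of matching $X_1,\dots,X_m$ with $(Y_l)_{l\leq n,\,l\neq j}$. In particular, $F^{(n)}=F_m$. Put
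\[
\bar F=\frac1n\sum_{j\leq n}F^{(j)},\qquad v_j=\bar F-F^{(j)},\qquad u(x)=\min_{j\leq n}\{\ell(x,Y_j)-v_j\}.
\]
These objects do not depend on $X_n$. They satisfy $|v_j|\leq2M$, $|u(X_i)|\leq3M$ and
\begin{equation}\label{eq:cavity}
F_n=\bar F+u(X_n),\qquad\sum_{j\leq n}v_j=0,\qquad\E[v_j\mid Y_j]=\frac mn\,\bar u_m(Y_j).
\end{equation}
That such marginal costs form a dual solution is classical in the theory of assignment markets \citep{Leonard83}. We include the short proof.

\begin{lemma}\label{lem:dual}
The numbers $(u(X_i))_{i\leq m}$ and $(v_j)_{j\leq m}$ form an optimal dual pair for $F_m$, and $\sum_{i\leq m}u(X_i)=\bar F$.
\end{lemma}

\begin{proof}
Feasibility is clear. Let $\tau$ be optimal for $F^{(n)}$, and fix $i\leq m$ and $j\leq n$. Form a multigraph from the edges of $\tau$ other than $(i,\tau(i))$, the edge $(i,j)$, and an optimal matching for $F^{(j)}$. Add a dummy vertex joined to $Y_n$ and $Y_{\tau(i)}$. The result is bipartite and $2$-regular, so it splits into two perfect matchings. Removing the dummy vertex gives
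\[
F^{(n)}-\ell(X_i,Y_{\tau(i)})+\ell(X_i,Y_j)+F^{(j)}\geq F^{(n)}+F^{(\tau(i))}.
\]
As $j$ is arbitrary, $u(X_i)+v_{\tau(i)}=\ell(X_i,Y_{\tau(i)})$. Summing over $i$ proves both claims.
\end{proof}

The next lemma transfers upper tail bounds for the $v_j$ to lower tail bounds for $u$ at a new point. Low sublevel sets of $u$ are described by the few indices with large $v_j$, so an argument of Occam's razor type \citep{BEHW87} applies.

\begin{lemma}\label{lem:tail}
We have $\E[u(X_n)_-^2]\leq CL\big(\E[(v_1)_+^2]+L^2\big)$.
\end{lemma}

\begin{proof}
Let $h=\lceil\log(1/\eta)\rceil\leq CL$. For $z\in\{0,1,2,\dots\}^n$ put
\[
A_z=\{x:\ell(x,Y_j)\leq z_j-h\text{ for some }j\leq n\},\qquad N_z=\#\{i\leq m:X_i\in A_z\}.
\]
By \eqref{eq:mass}, $\gamma(A_0)\leq\eta$. Given the $Y_j$, the count $N_z$ is binomial, and $\exp(m\gamma(A_z)/2-N_z)$ has mean at most one. Consider the probability weights $q(z)=\prod_jq_0(z_j)$, where $q_0(0)=1-\eta$ and $q_0(l)=\eta/(l(l+1))$ for $l\geq1$. Sum the exponential bound over $z$ with these weights and apply Jensen's inequality. For every \emph{random} vector $z$ we obtain
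\begin{equation}\label{eq:occam}
\tfrac m2\,\E[\gamma(A_z)]\leq\E[N_z-\log q(z)].
\end{equation}

Fix an integer $r\geq1$, choose $z_j=(\lceil v_j\rceil-r+h)_+$, and let $K_r=\#\{j:v_j>r-h-1\}$. Then $\{u\leq-r\}\subseteq A_z$. If $X_i\in A_z\setminus A_0$, then $u(X_i)\leq1-r$. By Lemma~\ref{lem:dual}, the partner of $X_i$ then satisfies
\[
v_{\tau(i)}=\ell(X_i,Y_{\tau(i)})-u(X_i)>r-h-1.
\]
Thus $N_z\leq N_0+K_r$. At most $K_r$ of the $z_j$ are positive, and $\log(l+1)\leq h+\eta l$. Hence $-\log q(z)\leq2\eta n+3hK_r+2\eta\sum_jz_j$. Since $z_j\leq2M+h$, inequality \eqref{eq:occam} yields
\[
\PP(u(X_n)\leq-r)\leq CL\,\PP(v_1>r-h-1)+CB^2\eta.
\]
Multiply by $2r+1$ and sum over $r\leq3B^3$. Values of $u(X_n)_-$ above $3B^3$ require $M>B^3$, and they contribute at most $C$ by \eqref{eq:max}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
The bound on the mean is Lemma~\ref{lem:energy}. By the Efron--Stein inequality, symmetry and \eqref{eq:cavity}, we have $\Var[F_n]\leq2n\,\E[u(X_n)^2]$. It remains to show that $\E[u(X_n)^2]\leq CL^3$. Call a random variable \emph{negligible} if its $L^2$ norm is at most $CB^{-2}$. The symbol $\EC$ denotes a non-negative negligible variable that may change between occurrences. Put
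\[
\hat u(z)=\frac1m\sum_{i\leq m}w(z,X_i)u(X_i),\qquad\hat v(z)=\frac1m\sum_{j\leq m}w(z,Y_j)v_j,\qquad\chi=W\bar u_m.
\]

\textit{Step 1. Envelopes.} Let $\omega$ be the sum of the weights in either of these averages, at $z=Y_1$ or $z=X_n$. By \eqref{eq:max} and \eqref{eq:rows}, $(M+L)(\omega-1)$ is negligible. The mean of $v_1,\dots,v_m$ is $-v_n/m$, which is negligible. The mean of $u(X_1),\dots,u(X_m)$ is $\bar F/m=(F_m+v_n)/m$. By \eqref{eq:crude} and Lemma~\ref{lem:energy}, it is at most $CL+\EC$.

We apply Proposition~\ref{prop:envelope} to the dual pair of Lemma~\ref{lem:dual}. The points $Y_1,\dots,Y_m$ enter symmetrically, and $X_n$ is independent of $\hat v$. Hence
\begin{equation}\label{eq:lower}
\min\{\hat u(Y_1),\hat v(Y_1)\}\geq\chi(Y_1)-CL-\EC,\qquad\hat v(X_n)\geq W\bar u_n(X_n)-CL-\EC.
\end{equation}
By Lemma~\ref{lem:kernel}$(ii)$, $u(x)+v_j\leq CL$ whenever $w(x,Y_j)>0$. Averaging these constraints and using \eqref{eq:lower} gives
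\begin{equation}\label{eq:upper}
v_1\leq CL-\chi(Y_1)+\EC,\qquad u(X_n)\leq CL-W\bar u_n(X_n)+\EC.
\end{equation}

\medskip
\textit{Step 2. The mean potential.} Take conditional expectations given $Y_1$ in the first inequality of \eqref{eq:upper}. By \eqref{eq:cavity},
\[
2\chi(Y_1)\leq CL+|\chi-\bar u_m|(Y_1)+\EC.
\]
This is where the symmetry of the two samples is essential: the same function $\bar u_m$ gives both the envelope of $\hat u$ and the conditional mean of $v_1$. Lemma~\ref{lem:local} and $\gamma(\bar u_m)=0$ now imply
\begin{equation}\label{eq:chi}
\norm\chi_1=2\gamma(\chi_+)-\gamma(\chi-\bar u_m)\leq CL.
\end{equation}

\medskip
\textit{Step 3. Two properties of $\hat v$.} The difference $v_1-v_2=F^{(2)}-F^{(1)}$ is the effect of replacing $Y_2$ by $Y_1$ in a problem of size $m$. So Lemma~\ref{lem:local} gives $\E[w(Y_1,Y_2)(v_1-v_2)^2]\leq CL^2$. With $\omega=m^{-1}\sum_{j\leq m}w(Y_1,Y_j)$, the Cauchy--Schwarz inequality yields
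\[
(\omega v_1-\hat v(Y_1))^2\leq\frac1m\sum_{j\leq m}w(Y_1,Y_j)(v_1-v_j)^2+16M^2\omega|\omega-1|.
\]
By \eqref{eq:max} and \eqref{eq:rows}, we conclude that
\begin{equation}\label{eq:close}
\norm{v_1-\hat v(Y_1)}_2\leq CL.
\end{equation}

Next, let $\zeta(Y_1,Y_2)=\E[v_2\mid Y_1,Y_2]-\E[v_2\mid Y_2]$. The $m$ variables $\zeta(Y_j,Y_2)$ with $j\neq2$ are projections of $v_2$ onto mutually orthogonal subspaces. Thus $\E[\zeta(Y_1,Y_2)^2]\leq CB^4/m$. By \eqref{eq:cavity},
\[
\E[\hat v(Y_1)\mid Y_1]=\frac{w(Y_1,Y_1)}{n}\,\bar u_m(Y_1)+\frac{m-1}{n}\,\chi(Y_1)+\frac{m-1}{m}\int w(Y_1,y)\zeta(Y_1,y)\dif\gamma(y).
\]
Since $\gamma(w(Y_1,\cdot)^2)\leq\eta n$, the last term has second moment at most $C\eta B^4$. The first term is at most $\eta|\bar u_m(Y_1)|$. Therefore,
\begin{equation}\label{eq:condmean}
\E[\hat v(Y_1)\mid Y_1]\leq\chi(Y_1)+\EC.
\end{equation}

\medskip
\textit{Step 4. The upper tail of $v_1$.} We suppress the argument $Y_1$. By \eqref{eq:lower}, the variable $\Theta=\hat v-\chi+CL+\EC$ is non-negative. By \eqref{eq:condmean}, $\E[\Theta\mid Y_1]\leq CL+\EC$. We have $\hat v_+\leq\Theta+\chi_+$, while \eqref{eq:upper} gives $(v_1)_+\leq CL+\chi_-+\EC$. The $L^2$ norms of $\Theta$ and $\chi$ are at most $CB^2$, so their products with negligible variables have bounded mean. Conditioning on $Y_1$ and using $\chi_+\chi_-=0$ and \eqref{eq:chi}, we get
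\[
\E[\hat v_+(v_1)_+]\leq\E\big[(\Theta+\chi_+)(CL+\chi_-)\big]+C\leq CL\big(L+\norm\chi_1\big)\leq CL^2.
\]
Since $(v_1)_+\leq|v_1-\hat v|+\min\{\hat v_+,(v_1)_+\}$, this bound and \eqref{eq:close} show that $\E[(v_1)_+^2]\leq CL^2$.

\medskip
\textit{Step 5. Both tails of $u$.} Lemma~\ref{lem:tail} now gives $\norm{u(X_n)_-}_2\leq CL^{3/2}$. Also $|\gamma(W\bar u_n)|=|\gamma(\bar u_n(W1-1))|\leq C$, so \eqref{eq:upper} implies $\E[u(X_n)]\leq CL$. By \eqref{eq:cavity}, $\bar u_n(x)=\E[u(x)]-\E[u(X_n)]$. Jensen's inequality thus yields $\norm{(\bar u_n)_-}_2\leq CL^{3/2}$. A second use of \eqref{eq:upper} gives
\[
\norm{u(X_n)_+}_2\leq CL+\norm{W((\bar u_n)_-)}_2\leq CL^{3/2}.\qedhere
\]
\end{proof}

\section{Examples}\label{sec:examples}

Theorem~\ref{thm:main} gives a CLT with exact variance whenever $L^3/\kappa\to0$. We verify this condition in the two settings of the introduction.

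\subsection{Functional Data}

\begin{corollary}[Infinite dimension]\label{cor:functional}
Let $\mu=\nu$ be a Gaussian measure whose covariance satisfies \textbf{(F)}. Then \eqref{eq:introCLT} holds and $n\Var[\OT(\hat\mu_n,\hat\nu_n)]\sim\sigma_n^2$. If $\lambda_k\sim ak^{-\beta}$ with $a>0$ and $\beta>1$, then
\[
\sigma_n^2\sim a^2s_\beta\Big(\frac{b_\beta}{\log n}\Big)^{2\beta-1},
\]
where, in terms of Euler's beta function,
\begin{align*}
b_\beta&=\tfrac12\Beta\big(1-\tfrac1{2\beta},\tfrac1\beta\big),\\
s_\beta&=4^{1/\beta}\Big[\Beta\big(\tfrac12+\tfrac1{2\beta},1-\tfrac1\beta\big)-\Beta\big(1+\tfrac1{2\beta},1-\tfrac1\beta\big)\Big].
\end{align*}
In this case the Kolmogorov distance in \eqref{eq:introCLT} is $O((\log n)^{-1/3}\log\log n)$.
\end{corollary}

\begin{proof}
We have $\eps_n\to0$, so $k_n=\#\{k:\lambda_k\geq\eps_n\}\to\infty$. For $k\leq k_n$, equation \eqref{eq:rho} gives $\rho_k\geq1/2$, whence $\kappa\geq k_n/4$. Further, $B\leq3+\sum_k\lambda_k/\eps_n$ and $\eps_n>\lambda_{k_n+1}$. Thus \textbf{(F)} implies $L=o(k_n^{1/3})$, and Theorem~\ref{thm:main} applies.

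Now let $\lambda_k\sim ak^{-\beta}$. Put $K=(a/\eps_n)^{1/\beta}$ and define $\varrho(t)\in(0,1)$ by $(1-\varrho^2)/\varrho=t^\beta$. Then $\rho_{\lceil tK\rceil}\to\varrho(t)$ for $t>0$. Also $\rho_{\lceil tK\rceil}\leq\varrho(c't)$ for a constant $c'>0$ that depends on the spectrum. Dominated convergence gives
\[
\frac{\log n}K\to-\frac12\int_0^\infty\log(1-\varrho^2)\dif t,\qquad\frac\kappa K\to\int_0^\infty\varrho^2\dif t,\qquad\frac{\sigma_n^2}{\eps_n^2K}\to\int_0^\infty\frac{4\varrho^2}{(1+\varrho)^2}\dif t.
\]
Integrate the first and third limits by parts, with $s=\varrho^2$ and $z=(1-\varrho)/(1+\varrho)$, respectively. They become
\[
\frac12\int_0^1s^{-1/(2\beta)}(1-s)^{1/\beta-1}\dif s=b_\beta,\qquad2\int_0^1(1-z)\Big(\frac{4z}{1-z^2}\Big)^{1/\beta}\dif z=s_\beta.
\]
This proves the formula for $\sigma_n^2$. It also shows that $\kappa$ has order $\log n$ and that $L=O(\log\log n)$.
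\end{proof}

\begin{example}[Brownian paths]
Brownian motion and the Brownian bridge in $L^2[0,1]$ both have $\lambda_k\sim(\pi k)^{-2}$. Let $\varpi=\frac12\Beta(\frac14,\frac12)\approx2.622$ be the lemniscate constant. Then $b_2=\pi/\varpi$ and $s_2=4(\pi/\varpi-\varpi/3)$. For two samples from either process,
\[
\sqrt{n\log^3n}\;\Big(\OT(\hat\mu_n,\hat\nu_n)-\E[\OT(\hat\mu_n,\hat\nu_n)]\Big)\konvD\NC\bigg(0,\ \frac4{\varpi^4}\Big(1-\frac{\varpi^2}{3\pi}\Big)\bigg).
\]
The limiting variance is approximately $0.0229$.
\end{example}

\begin{example}[Local alternatives]
Let $\mu=\NC(0,\Sigma)$ and $\nu=\NC(y_0,\Sigma)$, where $\Sigma$ satisfies \textbf{(F)}. The quantities in \eqref{eq:params} do not depend on $y_0$. The normal approximation is therefore uniform over $y_0\in\HC$, with
\[
\sigma_n^2=4\sum_k\lambda_k^2(1-\rho_k)^2+8\langle y_0,\Sigma y_0\rangle.
\]
The second term is the variance of the Kantorovich potentials in the classical CLT. For Brownian paths, the transition between null and alternative occurs when $\langle y_0,\Sigma y_0\rangle$ has order $(\log n)^{-3}$.
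\end{example}

\subsection{Euclidean Spaces of Growing Dimension}

\begin{corollary}[High dimension]\label{cor:high}
Let $\mu=\nu=\NC(0,I_d)$ and $\rho=(1-n^{-2/d})^{1/2}$. If $n,d\to\infty$ with $\log n=o(d^{4/3})$, then
\[
\sqrt{\frac nd}\;\frac{\OT(\hat\mu_n,\hat\nu_n)-\E[\OT(\hat\mu_n,\hat\nu_n)]}{2(1-\rho)}\konvD\NC(0,1),
\]
and the variance of the left-hand side tends to one.
\end{corollary}

\begin{proof}
Equation \eqref{eq:rho} gives $\rho_k=\rho$ for all $k$. Thus $\sigma_n^2=4d(1-\rho)^2$ and $\kappa=d\rho^2\geq c\min(d,\log n)$. Since $B=3+\kappa n^{2/d}$, we have $L\leq\log(3+\kappa)+2(\log n)/d=o(\kappa^{1/3})$.
\end{proof}

\begin{remark}[On the assumptions]
The condition $L^3/\kappa\to0$ fails in fixed finite dimension and for exponentially decaying eigenvalues, and we make no claim in these cases. Gaussianity gives the explicit symmetric form \eqref{eq:ell} of the reduced cost. Equal sample sizes are needed for the symmetry in Step~2 of the proof of Theorem~\ref{thm:reduced}. In particular, the one-sample cost $\OT(\hat\mu_n,\mu)$ is not covered.
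\end{remark}

\appendix
\section{Appendix}\label{app}

\subsection*{Construction of the Cheap Coupling}

We generate the coupling one coordinate at a time and let each correlation depend on the preceding coordinates. This preserves both marginals. The correlations steer the accumulated cost towards a target of order $L$, with the drift of a Brownian bridge. Adaptive control of an information density is also used in channel coding with feedback \citep{WSA20}.

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Let $h=C_1L$ and $\beta_0=C_2h/\kappa$, where the constants $C_1\geq120$ and $C_2\geq8$ are chosen in Step~3. Until then, $c$ and $C$ do not depend on $C_1$ or $C_2$. We take $C_0\geq C_1C_2^2$, so that $\beta_0\leq1/8$ and $\beta_0^2\kappa\leq h$. In this proof, subscripts denote coordinates.

\medskip
\textit{Step 1. The coupling.} Let $Z,Z'\sim\gamma$ be independent and put
\[
D_k=\frac{\rho_k}2(Z_k^2-Z_k'^2),\qquad R_k=h+\sum_{j>k}\rho_j^2,\qquad b_k=\sum_{j\leq k}\frac{D_j}{R_j}.
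\]
For $1\leq k\leq d$, let $\beta_k$ be the truncation of $\beta_0-b_{k-1}$ to $[-1/4,1/4]$, and let $r_k=\rho_k(1-\beta_k\theta_k)\in(0,1)$. Define
\[
X_k=\sqrt{\tfrac{1+r_k}2}\,Z_k'+\sqrt{\tfrac{1-r_k}2}\,Z_k,\qquad Y_k=\sqrt{\tfrac{1+r_k}2}\,Z_k'-\sqrt{\tfrac{1-r_k}2}\,Z_k.
\]
Define $(X^0,Y^0)$ in the same way with $\rho_k$ in place of $r_k$. The map $(Z,Z')\mapsto(X,Y)$ is a bijection. Given the earlier coordinates, $X_k$ and $Y_k$ are standard normal with correlation $r_k$. Hence $(X,Y)$ has a density $q$ with respect to $\gamma\otimes\gamma$, which is a product of bivariate Gaussian likelihood ratios. Successive integration shows that $q$ integrates to one in either variable.

Put $S=\sum_k(D_k+\beta_k\rho_k^2)$, $V=\sum_k\beta_k^2\rho_k^2$ and $N_k=\frac12[(1+\rho_k)Z_k^2+(1-\rho_k)Z_k'^2]$. Substitution in \eqref{eq:ell} and in the Gaussian density gives
\begin{align}
\ell(X,Y)&=\sum_k\frac{\rho_k}2\Big[\frac{1-r_k}{1-\rho_k}Z_k^2-\frac{1+r_k}{1+\rho_k}Z_k'^2\Big]=S+\sum_k\beta_k\rho_k^2(N_k-1),\label{eq:A1}\\
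\log\frac n{q(X,Y)}&=\sum_k\Big[\tfrac12\log\big(1+2\beta_k\rho_k^2-\beta_k^2\rho_k^2\theta_k\big)+(1-\beta_k\theta_k)D_k\Big]\notag\\
&\geq S-4V-\sum_k\beta_k\theta_kD_k.\label{eq:A2}
\end{align}
The last line uses $\log(1+t)\geq t-t^2$ for $t\geq-9/16$. Each coefficient in the definition of $X_k,Y_k$ changes by at most $|\beta_k|\rho_k\sqrt{\theta_k}$ when $r_k$ is replaced by $\rho_k$. Therefore,
\begin{equation}\label{eq:A3}
|X-X^0|_\theta^2+|Y-Y^0|_\theta^2\leq8V+4\sum_k\beta_k^2\rho_k^2(Z_k^2+Z_k'^2-2).
\end{equation}

\medskip
\textit{Step 2. A good event.} For $|s|\leq1/2$ we have $\E e^{sD_k}=(1-s^2\rho_k^2)^{-1/2}\leq e^{s^2\rho_k^2}$. Since $R_{k-1}=R_k+\rho_k^2\leq2R_k$, telescoping gives
\[
\sum_k\frac{\rho_k^2}{R_k^2}\leq\frac2h,\qquad\sum_k\frac{\rho_k^2}{R_k}\leq2\log(1+\kappa/h)\leq2h.
\]
Each of the following statements fails with probability at most $Ce^{-ch}$.
\begin{enumerate}
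\item[(a)] $\max_k|b_k|\leq1/8$. This follows from Doob's inequality for $\exp(\pm hb_k/32)$.
\item[(b)] $\sum_k\min(D_k^2/R_k,|D_k|)\leq Ch$. Indeed, the summands are independent, and
\[
\E\exp\big(\tfrac14\min(D_k^2/R_k,|D_k|)\big)\leq1+\E\big[D_k^2e^{|D_k|/4}\big]/R_k\leq1+C\rho_k^2/R_k.
\]
\item[(c)] $\sum_k\tilde b_{k-1}D_k\leq\frac14\sum_k\tilde b_{k-1}^2\rho_k^2+4h$, where $\tilde b_k=b_k\one\{|b_k|\leq1/8\}$. Here we use the supermartingale with terminal value $\exp(\frac14\sum_k\tilde b_{k-1}D_k-\frac1{16}\sum_k\tilde b_{k-1}^2\rho_k^2)$.
\item[(d)] The final sums in \eqref{eq:A1}, \eqref{eq:A2} and \eqref{eq:A3} are each at most $C(V+h)$. Each has the form $\sum_kH_kQ_k$, where $H_k$ is predictable with $|H_k|\leq|\beta_k|\rho_k\leq1$, and $Q_k$ is a centered quadratic polynomial in $(Z_k,Z_k')$ with $\norm{Q_k}_2\leq2$. Thus $\exp(c\sum_kH_kQ_k-C\sum_kH_k^2)$ has mean at most one.
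\end{enumerate}
Let $G$ be the event on which (a)--(d) hold.

\medskip
\textit{Step 3. Estimates on $G$.} By (a), no truncation occurs in $\beta_k$, and $|D_k|\leq R_k$. Changing the order of summation gives $\sum_k\rho_k^2b_{k-1}=\sum_kD_k-hb_d$. Hence $S=C_2h+hb_d$. Next, sum the identity
\[
R_kb_k^2-R_{k-1}b_{k-1}^2=-\rho_k^2b_{k-1}^2+2b_{k-1}D_k+D_k^2/R_k
\]
over $k$. The left-hand sides add up to $hb_d^2\geq0$, so (b) and (c) yield $\sum_k\rho_k^2b_{k-1}^2\leq Ch$. It follows that $V\leq2\beta_0^2\kappa+Ch\leq Ch$. By (d) and \eqref{eq:A1}--\eqref{eq:A3}, we have on $G$
\[
\ell(X,Y)\leq(C_2+C)h,\qquad q(X,Y)\leq ne^{-(C_2-C)h},\qquad|X-X^0|_\theta^2+|Y-Y^0|_\theta^2\leq Ch.
\]
Choose $C_2\geq C+1$, and choose $C_1$ so large that $\PP(G^c)\leq\eta$. Then $q\leq ne^{-h}\leq\eta n$ on $G$. Regard $G$ as a set of pairs $(x,y)$ and put
\[
w(x,y)=\tfrac12\big[(q\one_G)(x,y)+(q\one_G)(y,x)\big].
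\]
This kernel takes values in $[0,\eta n]$ and satisfies $(i)$ and $(ii)$.

\medskip
\textit{Step 4. Proof of $(iii)$.} The integral in $(iii)$ equals $\E[(\varphi(X)-\varphi(Y))^2\one_G]$. Semi-concavity, applied at both $X$ and $X^0$, gives
\[
|\varphi(X)-\varphi(X^0)|\leq\big(|\nabla\varphi(X)|_*+|\nabla\varphi(X^0)|_*\big)|X-X^0|_\theta+\tfrac12|X-X^0|_\theta^2.
\]
Both points have law $\gamma$, so $\E[(\varphi(X)-\varphi(X^0))^2\one_G]\leq CL(\gamma(|\nabla\varphi|_*^2)+L)$. The same bound holds for $Y$ and $Y^0$. Finally, let $\varphi_\alpha$ be the coefficients of $\varphi$ in the orthonormal Hermite basis. Since $1-\prod_k\rho_k^{\alpha_k}\leq\sum_k\alpha_k\theta_k$ for every multi-index $\alpha$,
\[
\E\big[(\varphi(X^0)-\varphi(Y^0))^2\big]=2\sum_\alpha\Big(1-\prod_k\rho_k^{\alpha_k}\Big)\varphi_\alpha^2\leq2\gamma(|\nabla\varphi|_*^2).
\]
The three bounds together prove $(iii)$.
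\end{proof}

\end{document}
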